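\documentclass[11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\ps}[2]{\left\langle #1,#2 \right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Isotropic curvature and the maximal convex \\ conditions preserved by the Ricci flow}
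\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We consider convex curvature conditions which are preserved by the Ricci flow on compact manifolds. In dimension 4, such a condition is either a lower bound on the scalar curvature or implies half nonnegative isotropic curvature. In dimension $n\ge5$ the same holds with nonnegative isotropic curvature, provided $\CP^2\times\re^{n-4}$ satisfies the condition. In particular nonnegative isotropic curvature is maximal in every dimension $n\ge 5$.

The proviso cannot be removed for any $n\ge5$: there are then infinitely many maximal invariant cones.

We also prove the converse of Hamilton's maximum principle for convex curvature conditions.
\end{abstract}

\section{Introduction}

A Riemannian manifold of dimension $n\ge4$ has \emph{nonnegative isotropic curvature} ($NNIC$), in the sense of Micallef and Moore \cite{mm}, if
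\[R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\ge0\]
in every orthonormal $4$-frame. On an oriented $4$-manifold one can impose this inequality on the positive frames only, or on the negative frames only. This gives the conditions $NNIC_+$ and $NNIC_-$ studied by Richard and Seshadri \cite{rs2}. We use the same names for the corresponding cones in the space $\cA_n=S^2_B\Lambda^2\re^n$ of algebraic curvature operators.

By a \emph{curvature set} we mean a closed convex $SO(n)$-invariant subset $F\subset\cA_n$ with nonempty interior. It is a \emph{curvature cone} if it is a cone with the identity $\Id$ in its interior, and it is \emph{unoriented} if it is $O(n)$-invariant. There are two ways in which $F$ can be compatible with the Ricci flow:
\begin{enumerate}
\item $F$ is \emph{preserved} if every Ricci flow on a compact oriented manifold whose curvature lies in $F$ at time $0$ has curvature in $F$ at all later times.
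\item $F$ is \emph{invariant} if solutions of Hamilton's ODE $R'=R^2+R^\#$ which start in $F$ remain in $F$.
\end{enumerate}
By Hamilton's maximum principle \cite{ham}, invariant sets are preserved. The cone $NNIC$ is invariant (Brendle and Schoen \cite{bs}, Nguyen \cite{ngu}), and so are $NNIC_\pm$ (see \cite{rs2}). The sets $\{\scal\ge c\}$ with $-\infty\le c<\infty$ are also invariant. We call a curvature set \emph{proper} if it is not of this last form.

The main theorem of \cite{rs2} says that in dimension $4$ every proper invariant curvature cone lies in $NNIC_+$ or in $NNIC_-$. For $n\ge5$, Gururaja, Maity and Seshadri \cite{gms} proved that the particular cones produced by Wilking's construction \cite{wil} lie in $NNIC$. Our main result extends both statements.

\begin{thm}\label{main}
Let $F\subset\cA_n$ be a proper curvature set which is preserved by the Ricci flow.
\begin{enumerate}
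\item If $n=4$, then $F\subset NNIC_+$ or $F\subset NNIC_-$. If $F$ is unoriented, then $F\subset NNIC$.
\item If $n\ge5$ and $F$ contains the curvature operator of $\CP^2\times\re^{n-4}$ at some scale, then $F\subset NNIC$.
\end{enumerate}
In particular, for $n\ge5$, a preserved curvature set which strictly contains $NNIC$ is a lower bound on the scalar curvature.
\end{thm}

The hypothesis in (2) holds as soon as $F$ contains the curvature operator of $\Sp^2\times\re^{n-2}$. It therefore holds for every cone containing the nonnegative operators, and in particular for Wilking's cones. Part (2) also shows that, among convex conditions, the Ricci flow theory of positive isotropic curvature (completed in all dimensions by Brendle and Tsiamis \cite{bt}) has no weaker preserved hypothesis to start from, short of a scalar curvature bound.

In Section \ref{sec:max} we prove Theorem \ref{main} for invariant sets. Whether a cone can be preserved without being invariant is left open in \cite[Section 1]{rs1} and in \cite[Section 1.2]{ric}. We show in Section \ref{sec:conv} that it cannot.

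\begin{thm}\label{converse}
A curvature set $F\subset\cA_n$ is preserved by the Ricci flow if and only if it is invariant.

More precisely, suppose that $F$ is not invariant. Let $M$ be a compact oriented manifold of constant curvature $\kappa$, where $\kappa\Id$ is interior to $F$. Then $M$ carries a metric with curvature in the interior of $F$ whose Ricci flow does not keep its curvature in $F$.
\end{thm}

For a curvature cone one can take $M=\Sp^n$. This has the following consequence.

\begin{cor}\label{spheres}
Let $n\ge4$ and let $\cC$ be a proper curvature cone containing all operators of nonnegative sectional curvature. Then $\Sp^n$ has a metric with curvature in the interior of $\cC$ whose Ricci flow leaves $\cC$. In particular neither positive sectional curvature nor positive Ricci curvature is preserved on $\Sp^n$.
\end{cor}

Earlier examples of this kind were found in particular dimensions by using special geometry; see for instance \cite{bk,gz,max}.

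One would like to remove the extra hypothesis from Theorem \ref{main}(2), so as to get the theorem of \cite{rs2} in all dimensions. In Section \ref{sec:ex} we show that this is impossible in every dimension $n\ge5$, even if $NNIC$ is replaced by a finite list of cones.

\begin{thm}\label{examples}
Let $n\ge5$.
\begin{enumerate}
\item Every compact set of positive curvature operators lies in a proper unoriented invariant curvature cone $\cC$ which is not contained in $NNIC$. Moreover $\cC$ can be chosen so that, on a compact manifold, the normalized Ricci flow takes any metric with curvature in the interior of $\cC$ to a metric of constant positive curvature.
\item Infinitely many cones are maximal among the proper invariant curvature cones. The same is true among the unoriented ones.
\end{enumerate}
\end{thm}

The number of maximal cones is thus two for $n=4$ (one in the unoriented case), and infinite for every $n\ge5$. The construction uses the linear maps $\ell_{a,b}$ of B\"ohm and Wilking \cite{bw}. To our recollection, B\"ohm and Wilking have also announced invariant cones, in large dimensions, defined by a bound on the ratio of the Weyl tensor to the scalar curvature. Such cones would not lie in $NNIC$. We do not know a published proof and make no use of them.

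We end with the limits of these results. The interior of $F$ has to be nonempty in Theorem \ref{main}, as the cone of Einstein operators with $\scal\ge0$ shows. Convexity is assumed throughout. Beitz \cite{bei} has shown that some nonconvex sets are preserved, and we do not know whether Theorem \ref{main} extends to them. We also do not classify the maximal cones for $n\ge5$.

\section{Elementary observations about curvature sets}

\subsection{Curvature operators and curvature sets}

Our conventions are those of \cite{bw,rs2}. We put $R_{ijkl}=\ps{R(e_i\wedge e_j)}{e_k\wedge e_l}$, so that $\Id$ is the curvature operator of the unit sphere and $\scal=2\tr$. The inner product on $\cA_n$ is $\ps{R}{S}=\tr(RS)$, and inequalities between operators are inequalities between quadratic forms on $\Lambda^2\re^n$. For symmetric endomorphisms $A,A'$ of $\re^n$ we write
\[(A\wedge A')(u\wedge v)=\tfrac12(Au\wedge A'v+A'u\wedge Av).\]
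One has
\[\cA_n=\re\Id\oplus(S^2_0\re^n\wedge\id)\oplus\cW,\]
where $\cW$ consists of the operators with $\ric=0$. For $n\ge5$ the summands are irreducible under $SO(n)$. For $n=4$ the last one splits into the irreducible spaces $\cW_+$ and $\cW_-$.

A curvature set $F$ is the closure of its interior. Both $F$ and its interior are stable under averaging over compact subgroups of $SO(n)$. In particular the interior contains a multiple of $\Id$.

\begin{dfn}
The recession cone of $F$ is $F_\infty=\{V\ |\ F+V\subset F\}$. An inner normal at $R\in\partial F$ is a nonzero $\Lambda\in\cA_n$ such that $\ps{\Lambda}{S-R}\ge0$ for all $S\in F$.
\end{dfn}

The cone $F_\infty$ is closed, convex and $SO(n)$-invariant. It contains every limit of a sequence $R_k/t_k$ with $R_k\in F$ and $t_k\to+\infty$.

\begin{lem}\label{span}
If $V\in F_\infty$ is traceless, then $F_\infty$ contains the linear span of the $SO(n)$-orbit of $V$.
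\end{lem}
\begin{proof}
The average of the orbit is $0$. Hence a linear form which is nonnegative on $F_\infty$ vanishes on the orbit, and on its span. Since $F_\infty$ is the intersection of the half-spaces defined by these forms, the lemma follows.
\end{proof}

\subsection{Invariant curvature sets}

Identify $\Lambda^2\re^n$ with $\mathfrak{so}(n)$. For symmetric operators $R,S$ on this space, $R\#S$ is the symmetric operator defined by
\[\ps{(R\#S)\eta}{\eta}=-\tfrac12\tr(\ad_\eta R\,\ad_\eta S).\]
If $R,S\ge0$, then
\begin{equation}\label{sharp}
\ps{(R\#S)\eta}{\eta}=\tfrac12\bigl|S^{1/2}\ad_\eta R^{1/2}\bigr|^2\ge0 .
\end{equation}
Let $Q(R)=R^2+R\#R$, and let $B$ be the symmetric bilinear map with $B(R,R)=Q(R)$. We use the following standard facts (see \cite[Section 2]{bw}).
\begin{itemize}
\item $Q$ maps $\cA_n$ to $\cA_n$ and $\cW$ to $\cW$. It acts factor by factor on the curvature operator of a product.
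\item $\ps{B(R_1,R_2)}{R_3}$ is symmetric in its three arguments.
\item $B(R,\Id)=\ric(R)\wedge\id$. In particular $Q(\Id)=(n-1)\Id$, $B(\cW,\Id)=0$ and $\scal(Q(R))=|\ric(R)|^2$.
\item If $R$ is diagonal in the basis $e_i\wedge e_j$, with eigenvalues $K_{ij}$, then so is $Q(R)$, with eigenvalues $K_{ij}^2+\sum_{k\ne i,j}K_{ik}K_{jk}$.
\end{itemize}

Along a Ricci flow, in Uhlenbeck's evolving orthonormal frames, the curvature operator satisfies
\begin{equation}\label{evol}
\partial_tR=\Delta R+2Q(R).
\end{equation}

\begin{thm}[Hamilton \cite{ham}]\label{hamilton}
A curvature set $F$ is invariant if and only if $\ps{\Lambda}{Q(R)}\ge0$ for every $R\in\partial F$ and every inner normal $\Lambda$ at $R$. In that case $F$ is preserved by the Ricci flow.
\end{thm}

\subsection{The curvature operator of $\CP^2\times\re^{n-4}$}

Let $n\ge4$ and write $\re^n=\re^4\oplus\re^{n-4}$. Denote by $\Pi_1,\Pi_2,\Pi_3$ the orthogonal projections of $\Lambda^2\re^n$ onto $\Lambda^2\re^4$, $\re^4\wedge\re^{n-4}$ and $\Lambda^2\re^{n-4}$. The forms
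\[\omega_1=\tfrac{e_1\wedge e_2+e_3\wedge e_4}{\sqrt2},\qquad
\omega_2=\tfrac{e_1\wedge e_3-e_2\wedge e_4}{\sqrt2},\qquad
\omega_3=\tfrac{e_1\wedge e_4+e_2\wedge e_3}{\sqrt2}\]
are an orthonormal basis of $\Lambda^2_+\re^4$. Let $W\in\cW$ be the operator with eigenvalues $2,-1,-1$ on $\omega_1,\omega_2,\omega_3$ which vanishes on their orthogonal complement. Up to scale, the curvature operator of $\CP^2\times\re^{n-4}$ is
\[P=\Pi_1+W.\]
Define
\[\iota(R)=\tfrac12\bigl(\ps{R\omega_2}{\omega_2}+\ps{R\omega_3}{\omega_3}\bigr)
=\tfrac14\bigl(R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\bigr).\]
The condition that $\iota$ be nonnegative on the $SO(n)$-orbit of $R$ is $NNIC$ if $n\ge5$, and $NNIC_+$ if $n=4$.

Let $H\subset SO(4)$ be the stabilizer of the line $\re\omega_1$, and let $G=H\times SO(n-4)$. The next proposition is checked in the Appendix.

\begin{prop}\label{reduction}
The average of $R\in\cA_n$ over $G$ has the form $x\Pi_1+y\Pi_2+z\Pi_3+wW$ with $x-w=\iota(R)$. On such operators Hamilton's ODE is
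\begin{equation}\label{ode}
\begin{aligned}
x'&=3x^2+(n-4)y^2, &\qquad y'&=y\bigl(3x+(n-5)z+y\bigr),\\
w'&=3w^2, & z'&=(n-5)z^2+4y^2.
\end{aligned}
\end{equation}
The average over $G$ of the curvature operator of $\Sp^2\times\re^{n-2}$ is $P/6$.
\end{prop}

The variable $z$ plays no role if $n=5$, and neither $y$ nor $z$ does if $n=4$.

\section{$NNIC$ as a maximal invariant curvature condition}\label{sec:max}

The aim of this section is the following statement.

\begin{thm}\label{mainode}
The conclusions of Theorem \ref{main} hold for every proper invariant curvature set.
\end{thm}

We need two lemmas. For cones the first one is due to Richard and Seshadri \cite{rs1}, and we adapt their proof.

\begin{lem}\label{weyl}
Let $n\ge4$. An invariant curvature set $F$ with $\cW\subset F_\infty$ is not proper.
\end{lem}
\begin{proof}
Let $Z$ be the curvature operator of the product of $\Sp^2$ with hyperbolic $(n-2)$-space. It is conformally flat, so it is the sum of a multiple of $\Id$ and a nonzero $Z_0\in S^2_0\re^n\wedge\id$. Let $V$ be the Weyl part of $Q(Z_0)$. Since $B(\cW,\Id)=0$, this is also the Weyl part of $Q(Z)$. Now $Q(Z)$ is the curvature operator of a product of two spheres, of curvatures $1$ and $n-3$. Hence $V\neq0$.

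We claim that $Z_0\in F_\infty$. Suppose not, and let $\kappa\Id$ be interior to $F$. Then $R=\kappa\Id+\tau Z_0$ lies on $\partial F$ for some $\tau>0$. An inner normal $\Lambda$ at $R$ satisfies $\ps{\Lambda}{Z_0}<0$, and it is orthogonal to $\cW$ because $F+\cW=F$. After averaging $\Lambda$ over $SO(2)\times SO(n-2)$, which fixes $R$ and $Z_0$, we have $\Lambda=\alpha\Id-\beta Z_0$ with $\beta>0$. For every $s\in\re$, $\Lambda$ is also an inner normal at $R+sV$. Using $Q(V)\in\cW$ and $B(V,\Id)=0$, we get
\[0\le\ps{\Lambda}{Q(R+sV)}=\ps{\Lambda}{Q(R)}-2s\beta\tau|V|^2 .\]
This fails for large $s$, which proves the claim.

By Lemma \ref{span}, $F_\infty$ contains all traceless operators. So $F$ is defined by requiring $\scal$ to lie in a closed interval. This interval has no upper endpoint, because $\scal(Q(R))=|\ric(R)|^2$ is positive somewhere on each level set of $\scal$.
\end{proof}

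\begin{lem}\label{blow}
If an invariant curvature set $F$ contains $x\Id+wW$, with $w>0$ and $(n-1)x<3w$, then $W\in F_\infty$.
\end{lem}
\begin{proof}
The solution of Hamilton's ODE starting at this operator is
\[\frac{x}{1-(n-1)xt}\,\Id+\frac{w}{1-3wt}\,W .\]
As $t\to1/(3w)$, the first coefficient stays bounded and the second tends to $+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainode}]
\emph{The case $n=4$.} This follows the averaging argument of \cite{rs2}. Suppose that $F\not\subset NNIC_+$. Some interior point of $F$ then has $\iota<0$. Its average over $G$ is an interior point $x\Id+wW$ with $x<w$.

We may assume that $w>0$. Indeed, otherwise $x<0$, and averaging over $SO(4)$ shows that $x\Id$ is interior, so we can replace $w$ by a small positive number. Lemmas \ref{blow} and \ref{span} now give $\cW_+\subset F_\infty$. In the same way, $F\not\subset NNIC_-$ implies $\cW_-\subset F_\infty$. By Lemma \ref{weyl} these two inclusions cannot both hold. If $F$ is unoriented, we use in addition that a reflection exchanges $NNIC_+$ and $NNIC_-$, whose intersection is $NNIC$.

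\medskip
\emph{The case $n\ge5$.} Since $Q(P)=3P$ and $F$ contains a positive multiple of $P$, we have $P\in F_\infty$. Suppose that $F\not\subset NNIC$. By Proposition \ref{reduction}, $F$ contains an operator
\[R=x_0\Pi_1+y_0\Pi_2+z_0\Pi_3+w_0W\qquad\text{with } x_0<w_0.\]
We will follow the solution of \eqref{ode} which starts at $R+\eps^{-1}P\in F$, for small $\eps>0$. Constants below do not depend on $\eps$.

We have $w(0)=w_0+\eps^{-1}>0$, and $w$ increases. Put
\[u=1-\frac xw,\qquad \eta=\frac yw,\qquad \zeta=\frac zw,\qquad \varrho=(\eta^2+\zeta^2)^{1/2},\]
and introduce the time $s$ given by $ds=w\,dt$. Then $w=w(0)e^{3s}$ and
\begin{align*}
\dot u&=3u(1-u)-(n-4)\eta^2,\\
\dot\eta&=-3u\eta+(n-5)\eta\zeta+\eta^2,\\
\dot\zeta&=-3\zeta+(n-5)\zeta^2+4\eta^2 .
\end{align*}
Since $u(0)=\eps(w_0-x_0)/(1+\eps w_0)$, there are $c,C_0>0$ such that $c\eps<u(0)<1-\eps$ and $\varrho(0)\le C_0\eps$ for small $\eps$. Let $[0,s_*)$ be the largest interval on which
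\[s<\eps^{-1/2},\qquad \varrho<2C_0\eps,\qquad c\eps<u<1-\eps .\]
The solution is bounded on this interval, so one of these inequalities becomes an equality at $s_*$.

As $u>0$, we have $\frac{d}{ds}\varrho^2\le C\varrho^3$. Hence $\varrho^2\le C_0^2\eps^2+C'\eps^{5/2}$, and $\varrho(s_*)<2C_0\eps$ for small $\eps$. Next, $u(1-u)$ is at least a fixed positive multiple of $\eps$, while $\eta^2=O(\eps^2)$. For small $\eps$ this gives $\dot u\ge2u(1-u)$, that is
\[\frac{d}{ds}\log\frac{u}{1-u}\ge2 .\]
So $u$ increases, and $s_*=O(|\log\eps|)<\eps^{-1/2}$. The only remaining possibility is $u(s_*)=1-\eps$.

At time $s_*$ the solution, which lies in $F$, equals
\[w\,(W+\eps\Pi_1+\eta\Pi_2+\zeta\Pi_3)=w\,(W+O(\eps)),\qquad w\ge w_0+\eps^{-1}.\]
Letting $\eps\to0$ gives $W\in F_\infty$. Since $\cW$ is irreducible, Lemma \ref{span} yields $\cW\subset F_\infty$. By Lemma \ref{weyl} this contradicts the properness of $F$.
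\end{proof}

\section{The converse of Hamilton's maximum principle}\label{sec:conv}

In this section we prove Theorem \ref{converse}. We choose a boundary point of $F$ at which $Q$ points outwards, realize it by a germ of metric for which the term $\Delta R$ in \eqref{evol} is too small to compensate, and insert this germ in a space form.

The insertion ends with a logarithmic cutoff, as in Gromov's local flexibility lemma (see B\"ar and Hanke \cite{bh}). That lemma concerns open conditions, whereas our germ touches $\partial F$. Step 2 below deals with this difficulty.

\begin{lem}\label{ball}
If $F$ is not invariant, there are $R_*\in\partial F$, a unit vector $\Lambda\in\cA_n$ and $r>0$ such that $\ps{\Lambda}{Q(R_*)}<0$ and the closed ball of centre $R_*+r\Lambda$ and radius $r$ lies in $F$.
\end{lem}
\begin{proof}
Some solution of Hamilton's ODE leaves $F$. By continuous dependence we may assume that it starts in the interior. Call it $R(t)$ and let $t_1$ be the first time at which it meets $\partial F$. The distance $d(t)$ from $R(t)$ to $\partial F$ is Lipschitz on $[0,t_1]$.

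Suppose that $d$ is differentiable at $t\in(0,t_1)$. Let $R_*$ be a point of $\partial F$ nearest to $R(t)$, and let $\Lambda=(R(t)-R_*)/d(t)$. The ball of centre $R(t)$ and radius $d(t)$ lies in $F$. We have $d\le|R(\cdot)-R_*|$ with equality at $t$, so
\[d'(t)=\ps{\Lambda}{Q(R(t))}\ge\ps{\Lambda}{Q(R_*)}-Cd(t),\]
with $C$ independent of $t$. If $\ps{\Lambda}{Q(R_*)}$ were always nonnegative, we would get $d(t_1)\ge e^{-Ct_1}d(0)>0$, which is false.
\end{proof}

A hyperplane supporting $F$ at $R_*$ also supports the ball. Hence $\Lambda$ is an inner normal at $R_*$.

Consider now a metric $\delta+h$ near the origin of $\re^n$, where $\delta$ is the Euclidean metric. Let $\cR(h)(x)\in\cA_n$ be its curvature operator in the orthonormal frame $(\delta+h)^{-1/2}\partial_i$. The coordinate expression of the curvature gives
\begin{equation}\label{coord}
\cR(h)=Lh+\Phi_h(h,\partial^2h)+\Psi_h(\partial h,\partial h).
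\end{equation}
Here $\Phi_h$ and $\Psi_h$ are bilinear maps which depend smoothly on the value of $h$, and
\[(Lh)_{ijkl}=\tfrac12(\partial_j\partial_kh_{il}+\partial_i\partial_lh_{jk}-\partial_i\partial_kh_{jl}-\partial_j\partial_lh_{ik}).\]
For $x\neq 0$ put
\[[h](x)=|x|^{-2}|h(x)|+|x|^{-1}|\partial h(x)|+|\partial^2h(x)|.\]
If $[h](x)\le A$, $[k](x)\le A$, and $|x|$ is small in terms of $A$, then \eqref{coord} implies
\begin{equation}\label{lin}
|\cR(h+k)-\cR(h)-Lk|(x)\le C_A|x|^2\,[k](x).
\end{equation}

\begin{lem}\label{waves}
Let $\Lambda\in\cA_n$ be nonzero. There are vectors $\xi_1,\dots,\xi_m\in\re^n$, symmetric matrices $K_j$ and operators $N_j\in\cA_n$ such that the functions $(\xi_j\cdot x)^2$ span the quadratic forms on $\re^n$, and
\[L\bigl(f(\xi_j\cdot x)K_j\bigr)=f''(\xi_j\cdot x)N_j,\qquad\ps{\Lambda}{N_j}=1\]
for every $j$ and every smooth function $f$.
\end{lem}
\begin{proof}
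The formula for $L$ gives
\[L\bigl(f(\xi\cdot x)\,v\otimes v\bigr)=-\tfrac12f''(\xi\cdot x)\,(\xi\wedge v)\otimes(\xi\wedge v).\]
A curvature operator is determined by its sectional curvatures. So we can fix $v$ such that $\ps{\Lambda(\xi\wedge v)}{\xi\wedge v}\ne0$ for all $\xi$ in a nonempty open set. The functions $(\xi\cdot x)^2$, with $\xi$ in this open set, span the quadratic forms. Choose the $\xi_j$ there, and let $K_j$ be a suitable multiple of $v\otimes v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Compact oriented space forms exist for every $\kappa$ and $n$. In view of Theorem \ref{hamilton}, it is therefore enough to prove the second assertion. Take $R_*,\Lambda,r$ from Lemma \ref{ball} and $\xi_j,K_j,N_j$ from Lemma \ref{waves}. Fix $\theta>0$ with
\begin{equation}\label{theta}
n\theta+\ps{\Lambda}{Q(R_*)}<0 .
\end{equation}

\emph{Step 1: the germ.} The tensor $q_{ij}=-\frac13\sum_{k,l}(R_*)_{ikjl}x_kx_l$ satisfies $Lq=R_*$. By \eqref{coord}, $\cR(q)$ is an even function of $x$ with value $R_*$ at the origin. Thus
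\[\ps{\Lambda}{\cR(q)-R_*}=q_2(x)+O(|x|^4)\]
for some quadratic form $q_2$. Write $\theta|x|^2-q_2(x)=\sum_jc_j(\xi_j\cdot x)^2$ and set
\[h_1=q+\tfrac1{12}\sum_jc_j(\xi_j\cdot x)^4K_j .\]
By \eqref{lin}, the function $X=\cR(h_1)-R_*$ satisfies
\begin{equation}\label{germ}
X=O(|x|^2),\qquad\ps{\Lambda}{X}=\theta|x|^2+O(|x|^4).
\end{equation}

Let $R$ be the curvature tensor of $\delta+h_1$. The Christoffel symbols vanish at the origin, and so do the connection matrices $A_i\in\mathfrak{so}(n)$ of our frame. At the origin we therefore have
\[\Delta R=\sum_i\partial_i^2X+\sum_i(\partial_iA_i)\cdot R_* .\]
The last sum is tangent to the $SO(n)$-orbit of $R_*$. On this orbit $\ps{\Lambda}{\cdot}$ is minimal at $R_*$, so that sum is orthogonal to $\Lambda$. By \eqref{germ} and \eqref{theta},
\begin{equation}\label{exit}
\ps{\Lambda}{\Delta R+2Q(R)}(0)=2n\theta+2\ps{\Lambda}{Q(R_*)}<0 .
\end{equation}

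\emph{Step 2: moving away from $\partial F$.} Choose a smooth function $\psi_0$ on $\re$ which vanishes on $[-1,1]$, with $0\le\psi_0''\le1$ everywhere and $\psi_0''=1$ outside $[-2,2]$. For $s\in[0,1]$ and $\rho>0$ define
\[\psi_s(\tau)=(1-s)\psi_0(\tau)+\tfrac s2\tau^2,\qquad
k=\rho^2\sum_j\psi_s(\xi_j\cdot x/\rho)\,K_j .\]
From now on, all constants are independent of $\rho$ and $s$.

Since $|\psi_s(\tau)|\le\tau^2/2$ and $|\psi_s'(\tau)|\le|\tau|$, we have $[k]\le C$. Also $Lk=\sum_j\sigma_jN_j$, where $\sigma_j=\psi_s''(\xi_j\cdot x/\rho)\in[s,1]$. Put $\sigma=\sum_j\sigma_j\le m$. The $\xi_j$ span $\re^n$, so there is $c_*>0$ such that $\sigma\ge1$ whenever $|x|\ge c_*\rho$.

For $0<\mu\le1$, let $h_2=h_1+\mu k$ and $Y=\cR(h_2)-R_*$. By \eqref{lin},
\[Y=X+\mu\sum_j\sigma_jN_j+O(\mu|x|^2).\]
If $\mu$ and $r_1$ are small, \eqref{germ} then gives, for $|x|\le r_1$,
\begin{equation}\label{margin}
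\ps{\Lambda}{Y}\ge\tfrac\theta2|x|^2+\mu\sigma,\qquad|Y|\le C(|x|^2+\mu\sigma),
\end{equation}
with $C$ independent of $\mu$ and $r_1$. It follows that $|Y|^2\le C'(r_1^2+m\mu)\ps{\Lambda}{Y}$. We now fix $\mu$ and $r_1$, independently of $\rho$ and $s$, so small that $|Y|^2\le r\ps{\Lambda}{Y}$.

This inequality says that $\cR(h_2)$ lies in the closed ball $\mathcal B$ of centre $R_*+\frac r2\Lambda$ and radius $\frac r2$. Every point of $\mathcal B$ other than $R_*$ is interior to $F$. By \eqref{margin}, $\cR(h_2)(x)$ is thus interior to $F$ for $|x|\le r_1$, except when $x=0$ and $s=0$. Moreover, for $c_*\rho\le|x|\le r_1$ it belongs to
\[\mathcal B_\mu=\{S\in\mathcal B\ |\ \ps{\Lambda}{S-R_*}\ge\mu\}.\]
This is a compact subset of the interior of $F$, and it does not depend on $\rho$ or $s$.

\emph{Step 3: gluing to the space form.} Write the metric of $M$ as $\delta+h_\kappa$ in oriented normal coordinates at a point $p$, so that $[h_\kappa]\le C$ near $0$. The convex hull of $\mathcal B_\mu\cup\{\kappa\Id\}$ is a compact subset of the interior of $F$. Choose $\beta>0$ such that its $\beta$-neighbourhood is still in the interior.

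Let $\chi_0:\re\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For small $r_2\le r_1$ and for $J\ge1$, set
\[\chi(x)=\chi_0\bigl(J^{-1}\log(|x|/r_2)\bigr),\qquad h=\chi h_2+(1-\chi)h_\kappa .\]
Then $|x||\partial\chi|+|x|^2|\partial^2\chi|\le C/J$. Hence $[h]\le C$, and $Lh$ differs from $\chi Lh_2+(1-\chi)Lh_\kappa$ by at most $C/J$. Applying \eqref{lin} to the pairs $(0,h)$, $(0,h_2)$ and $(0,h_\kappa)$, we find for $|x|\le r_2$
\[\bigl|\cR(h)-\chi\cR(h_2)-(1-\chi)\kappa\Id\bigr|\le C(J^{-1}+r_2^2),\]
with $C$ independent of $J$, $r_2$, $\rho$ and $s$. Fix $J$ and $r_2$ so that the right hand side is less than $\beta$. Then fix $\rho$ with $c_*\rho\le r_2e^{-2J}$.

For $|x|\le r_2e^{-2J}$ we have $h=h_2$, and Step 2 applies. For $r_2e^{-2J}\le|x|\le r_2$ we have $\cR(h_2)\in\mathcal B_\mu$, so $\cR(h)$ is interior to $F$. Near $|x|=r_2$ we have $h=h_\kappa$. Thus $\delta+h$ extends to a smooth metric $g_s$ on $M$, depending smoothly on $s\in[0,1]$. Its curvature lies in $F$, and in the interior of $F$ if $s>0$.

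\emph{Step 4: the flow.} For $s=0$ the tensor $k$ vanishes near the origin, so $g_0=\delta+h_1$ near $p$. Along the Ricci flow starting at $g_0$, equations \eqref{evol} and \eqref{exit} give $\ps{\Lambda}{R(p,t)-R_*}<0$ for small $t>0$. Hence $R(p,t)\notin F$. The set $F$ is closed, and the Ricci flow on a compact manifold depends continuously on the initial metric in the $C^\infty$ topology. So the flow starting at $g_s$ also leaves $F$ when $s>0$ is small.
\end{proof}

Theorem \ref{main} now follows from Theorems \ref{converse} and \ref{mainode}.

\begin{proof}[Proof of Corollary \ref{spheres}]
The $\Lambda^2_+\re^4$-component of a unit decomposable $2$-form has squared norm at most $\frac12$. Hence $\Id+2W$ has nonnegative sectional curvature, while $\iota(\Id+2W)=-1$. The cone $\cC$ contains this operator, its mirror image, and $P$. By Theorem \ref{mainode} it is not invariant, and Theorem \ref{converse} applies with $M=\Sp^n$.
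\end{proof}

\section{Invariant cones outside $NNIC$ in dimensions at least 5}\label{sec:ex}

We recall two results of B\"ohm and Wilking. For small $b>0$ let $a=b+\frac{n-2}2b^2$, and define an equivariant automorphism of $\cA_n$ by
\[\ell(R)=R+2b\,\ric(R)\wedge\id+\tfrac2n(a-b)\scal(R)\,\Id .\]
It fixes $\cW$ pointwise, and $\ell(\Id)=(1+\eps_b)\Id$ with $\eps_b=2(n-1)a$. The following is \cite[Theorem 2]{bw} for this value of $a$.

\begin{thm}[\cite{bw}]
One has $\ell^{-1}Q(\ell R)=Q(R)+D(R)$, where
\begin{equation}\label{D}
D(R)=2a\ric\wedge\ric+2b^2\ric_0^2\wedge\id+b^2\,\frac{2(1-2b)-n(n-2)b^2}{n+2n(n-1)a}\,|\ric_0|^2\,\Id .
\end{equation}
Here $\ric=\ric(R)$ and $\ric_0$ is its traceless part.
\end{thm}

Call an unoriented curvature cone \emph{strictly invariant} if, for each of its nonzero elements $R$, we have $\scal(R)>0$ and $Q(R)$ lies in the interior of the tangent cone at $R$. A \emph{pinching family} is a continuous family $(\cC(s))_{0\le s<1}$ of unoriented curvature cones, with $\scal>0$ on their nonzero elements, which are strictly invariant for $s>0$ and tend to $\re_+\Id$ as $s\to1$.

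\begin{thm}[{\cite[Theorems 3.1 and 5.1]{bw}}]\label{pinch}
There is a pinching family which starts at the cone of $2$-nonnegative operators. For any pinching family, the normalized Ricci flow takes a compact manifold with curvature in the interior of $\cC(0)$ to one of constant positive curvature.
\end{thm}

Let $\mathcal O$ be the $O(n)$-orbit of $\Id+W$. Its elements are nonnegative, have a kernel of dimension $2$, and satisfy $\ric=(n-1)\id$. The assumption $n\ge5$ enters the construction through the next lemma.

\begin{lem}\label{strict}
If $n\ge5$, there is $c_0>0$ such that $T_1\#T_2\ge c_0\Id$ for all $T_1,T_2\in\mathcal O$.
\end{lem}
\begin{proof}
By compactness it suffices to show that $\ps{(T_1\#T_2)\eta}{\eta}>0$ for $\eta\ne0$. If this number vanishes, then by \eqref{sharp} $\ad_\eta$ maps the image of $T_1$ into the kernel of $T_2$. So $\ad_\eta$ has rank at most $4$.

On the other hand, let $\pm i\mu_1,\pm i\mu_2,\dots$ be the eigenvalues of $\eta$, with $\mu_1\ge\mu_2\ge\dots\ge0$ and $\mu_1>0$. If $n=5$, put $\mu_3=0$. Counted with multiplicity, the eigenvalues of $\ad_\eta$ include
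\[\pm i(\mu_1+\mu_2),\qquad\pm i(\mu_1+\mu_3),\qquad\pm i(\mu_1-\mu_2),\qquad\pm i(\mu_2+\mu_3).\]
The first two pairs are nonzero, and so is at least one of the last two. Thus the rank is at least $6$, a contradiction.
\end{proof}

For $0\le\eps<1$, let $\cE_\eps$ be the convex cone generated by the nonnegative curvature operators and by $\mathcal O-\eps\Id$. It is the cone over a compact convex subset of $\{\tr=1\}$ which depends continuously on $\eps$. In particular it is a proper unoriented curvature cone. Note that $\cE_0$ is the cone of nonnegative curvature operators.

\begin{prop}\label{cones}
Let $n\ge5$. If $b>0$ is small enough, then $\ell(\cE_\eps)$ is strictly invariant for all $\eps\in[0,\eps_b]$.
\end{prop}
\begin{proof}
Positive operators are interior to $\cE_\eps$, hence to all its tangent cones. So it suffices to show that $Q(R)+D(R)>0$ for every nonzero $R\in\cE_\eps$. Write
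\[R=S+T-\eps t\,\Id,\qquad S\ge0,\quad T=\sum_it_iT_i,\quad t=\sum_it_i,\]
with $T_i\in\mathcal O$ and $t_i\ge0$. Let $\sigma=\scal(S)$. Then $(\sigma,t)\neq(0,0)$ and $0\le\ric(S)\wedge\id\le\sigma\Id$.

By \eqref{sharp} and Lemma \ref{strict}, $Q(S+T)\ge T\#T\ge c_0t^2\,\Id$. Since $B(S+T,\Id)=\ric(S)\wedge\id+(n-1)t\,\Id$, we obtain
\begin{equation}\label{Qest}
Q(R)\ge\bigl(c_0-2(n-1)\eps\bigr)t^2\,\Id-2\eps t\,\ric(S)\wedge\id .
\end{equation}
Next, $\ric(R)=\ric(S)+(n-1)(1-\eps)t\,\id$, so $R$ and $S$ have the same traceless Ricci tensor. Hence \eqref{D} gives
\begin{equation}\label{Dest}
D(R)\ge D(S)+2\eps_b(1-\eps)t\,\ric(S)\wedge\id .
\end{equation}

For small $b$, the coefficient of $|\ric_0|^2\Id$ in \eqref{D} is at least $b^2/n$, and all three terms of $D(S)$ are nonnegative. Either $|\ric_0(S)|\ge\sigma/(2n)$, or $\ric(S)\ge\frac{\sigma}{2n}\id$. Using the third term of \eqref{D} in the first case and the first term in the second case, we get
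\[D(S)\ge\frac{b^2\sigma^2}{4n^3}\,\Id .\]

We now add \eqref{Qest} and \eqref{Dest}. Since $\eps\le\eps_b$, the coefficient of $t\ric(S)\wedge\id$ is $2\eps_b(1-\eps)-2\eps\ge-2\eps_b^2$. Therefore
\[Q(R)+D(R)\ge\Bigl(\frac{b^2}{4n^3}\,\sigma^2-2\eps_b^2\,\sigma t+\bigl(c_0-2(n-1)\eps_b\bigr)t^2\Bigr)\Id .\]
As $\eps_b=O(b)$, this quadratic form in $(\sigma,t)$ is positive definite for small $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
(1) Let $\cC=\ell(\cE_{\eps_b})$ with $b$ small. It is a proper unoriented curvature cone, and it is invariant by Proposition \ref{cones}. Since $\ell$ tends to the identity as $b\to0$, it contains any given compact set of positive operators once $b$ is small enough. It also contains
\[\ell\bigl((1-\eps_b)\Id+W\bigr)=(1-\eps_b^2)\Id+W,\]
on which $\iota$ equals $-\eps_b^2$. So $\cC\not\subset NNIC$.

For the convergence statement we build a pinching family starting at $\cC$. We first run through the cones $\ell(\cE_\eps)$, with $\eps$ decreasing from $\eps_b$ to $0$. We then continue with $\ell(\cE_0)\cap\cC(s)$, where $\cC(s)$ is the family given by Theorem \ref{pinch}. The two pieces match, because $\ell(\cE_0)\subset\cE_0\subset\cC(0)$. The second piece is continuous, because all the cones involved have $\Id$ in their interior. It is strictly invariant, because an intersection of two strictly invariant cones is strictly invariant. Theorem \ref{pinch} now applies.

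(2) We first check that every proper invariant curvature cone lies in a maximal one. By Lemmas \ref{blow}, \ref{span} and \ref{weyl}, no proper invariant curvature cone contains $\Id+nW$. The closure of the union of a chain of such cones is an invariant curvature cone. It is proper: otherwise $\Id+nW$ would be one of its interior points, and would belong to the union, which is convex. So Zorn's lemma applies.

By (1), for each integer $k\ge1$ there is a proper invariant cone which contains $P+\frac1k\Id$ and does not lie in $NNIC$. Enlarge it to a maximal one, $\mathcal M_k$. If there were only finitely many maximal cones, one cone $\mathcal M$ would equal $\mathcal M_k$ for infinitely many $k$. Being closed, $\mathcal M$ would contain $P$. Theorem \ref{mainode} would then give $\mathcal M\subset NNIC$, a contradiction. The same argument works within the class of unoriented cones.
\end{proof}

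\appendix

\section{Curvature operators fixed by $G$}

We prove Proposition \ref{reduction}. The group $H$ contains the copy of $SU(2)$ which fixes $\Lambda^2_+\re^4$ pointwise and acts irreducibly on $\Lambda^2_-\re^4$. On $\Lambda^2_+\re^4$, $H$ acts as the group $O(2)$ of rotations preserving the axis $\re\omega_1$. The endomorphisms of $\re^4$ which commute with this $SU(2)$ form the space $\re\id\oplus\Lambda^2_+\re^4$. Since $H$ fixes no nonzero self-dual form, only scalars commute with $H$ on $\re^4$.

The five spaces
\[\re\omega_1,\qquad\re\omega_2\oplus\re\omega_3,\qquad\Lambda^2_-\re^4,\qquad\re^4\wedge\re^{n-4},\qquad\Lambda^2\re^{n-4}\]
are the isotypic components of $\Lambda^2\re^n$ under $H$. A curvature operator fixed by $G$ therefore preserves each of them, and we check that it is scalar on each.
\begin{itemize}
\item On the first three this follows from irreducibility.
\item On the fourth it has the form $\id\otimes A$, where $A$ is symmetric and commutes with $SO(n-4)$. So $A$ is scalar.
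\item On the fifth it is an $SO(n-4)$-invariant curvature operator of $\re^{n-4}$, hence scalar.
\end{itemize}
By the Bianchi identity its traces on $\Lambda^2_+\re^4$ and $\Lambda^2_-\re^4$ agree. So the five eigenvalues can be written $x+2w$, $x-w$, $x$, $y$, $z$, which is the asserted form. The linear form $\iota$ is $G$-invariant and takes the value $x-w$ on this operator.

We turn to the ODE. An operator supported on $\Lambda^2_+\re^4\simeq\mathfrak{so}(3)$, with eigenvalues $\lambda_1,\lambda_2,\lambda_3$, is sent by $Q$ to the operator with eigenvalues $\lambda_i^2+2\lambda_j\lambda_k$, where $\{i,j,k\}=\{1,2,3\}$ (see \cite{ham}). Hence $Q(W)=3W$.

Since $W$ is Ricci flat, $B(W,\Id)=0$. The same identity in dimension $4$ gives $B(W,\Pi_1)=0$, and the product structure gives $B(W,\Pi_3)=0$. Thus $B(W,\Pi_2)=0$ as well, and the equation for $w$ decouples. The operator $x\Pi_1+y\Pi_2+z\Pi_3$ is diagonal in the basis $e_i\wedge e_j$, so the other three equations of \eqref{ode} follow from the formula for $Q$ on diagonal operators.

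Finally, the curvature operator of $\Sp^2\times\re^{n-2}$ is the projection onto $e_1\wedge e_2$. For its average we have $x+2w=\frac12$, $x-w=0$ and $y=z=0$. So the average is $P/6$.

\end{document}
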